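\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\newcommand{\innerprod}[2]{\langle #1 , #2 \rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[Generic growth of norms for DKG]{On the generic growth of Sobolev and Gevrey norms for solutions of the Dirac-Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirac-Klein-Gordon equations for a four-spinor on the cylinder $\R\times\T$, with arbitrary positive masses. For a dense $G_\delta$ set of analytic data, and so for some arbitrarily small data, we prove that the $H^s$ norm of the solution grows at least like $t^{s-o(1)}$ along a sequence of times, for every $s>0$. Moreover, the Gevrey norm is not polynomially bounded on strips of width $t^{-\theta}$ for any $\theta<1$. The same holds on $\R\times\T^2$ for generic data unless the solution blows up, and a finite-time version holds on $\R^2$ for two spinors with different masses. The growth is produced by a solitary wave of zero total energy which accelerates itself to nearly the speed of light. We construct it by a bifurcation in an accelerated frame and a controllability argument, without any spectral assumption.
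\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of the Dirac-Klein-Gordon (DKG) system
\begin{equation}\label{DKG}
\left\{
\begin{aligned}
  (-i\partial_t - i\balpha\cdot\nabla + M\bbeta)\psi &= \phi\bbeta\psi,
  \\
  (\partial_t^2-\Delta+m^2)\phi &= \innerprod{\bbeta\psi}{\psi},
\end{aligned}
\right.
\end{equation}
for $x\in\R\times\T^{n-1}$, where $n\in\{2,3\}$ and $\T=\R/2\pi\Z$. The spinor $\psi$ is $\C^4$-valued, the meson field $\phi$ is real, and $M,m>0$. The $4\times4$ Dirac matrices $\balpha^1,\balpha^2,\balpha^3,\bbeta$ are Hermitian, anticommute, and square to the identity. The charge $\norm{\psi(t)}_{L^2}^2$ is conserved. So is the energy, but it has no sign.

Smooth solutions are global in one space dimension by Chadam \cite{Chadam}, and in the plane by Gr\"unrock and Pecher \cite{GP}. In three dimensions this is open for large data; see the discussion in \cite{Borges}. Small solutions scatter on $\R^3$ and $\R^2$ under suitable conditions on the masses \cite{BH,BB}. Once a solution is known to be global, one wants to know how fast it can move its charge to high frequencies. For analytic data this is measured by the norms
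\[
  \norm{f}_{G^{\sigma,s}} = \norm{e^{\sigma\norm{D}}\angles{D}^s f}_{L^2},
  \qquad D=-i\nabla,\quad \norm{\xi}=\sum\nolimits_j\abs{\xi_j},
\]
with data $(\psi,\phi,\partial_t\phi)(0)$ in
\[
  X_0 = G^{\sigma_0,0}\times G^{\sigma_0,1/2}\times G^{\sigma_0,-1/2},\qquad \sigma_0>0 .
\]
Selberg and Tesfahun \cite{ST} proved that on the line the solution remains analytic in a strip whose width $\sigma(t)$ decays at most algebraically. In the plane, Selberg \cite{Selberg} obtained $\sigma(t)\ge\sigma_0e^{-At}$ and left the optimal rate open. Both proofs use an approximate conservation of charge, and they bound the $G^{\sigma(t),0}$ norm of $\psi(t)$ by a power of $1/\sigma(t)$. These results limit the transfer to high frequencies, but do not tell whether any takes place.

Lower bounds of this kind are the subject of a well-known problem of Bourgain \cite{Bourgain}. For the cubic Schr\"odinger equation, large finite growth of Sobolev norms is known on $\T^2$ \cite{CKSTT,GK}. On $\R\times\T^2$, Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed unbounded solutions, with a lower bound $\exp(c\sqrt{\log\log t})$ along a sequence of times. Faster, generic growth is known for the integrable Szeg\H o equation \cite{GG}.

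We show that for DKG the transfer occurs generically, and at an almost linear rate. Let $P_{\ge\Lambda}$ be the projection onto the frequencies $\abs{\xi}\ge\Lambda$.

\begin{theorem}\label{Thm1}
Let $M,m,\sigma_0>0$ and $n\in\{2,3\}$. There is a dense $G_\delta$ subset $\mathcal R$ of $X_0$ with the following property. If the solution of \eqref{DKG} with data in $\mathcal R$ exists for all $t\ge0$, then there are times $t_k\to\infty$ such that
\begin{equation}\label{Growth}
  \norm{P_{\ge t_k^{1-1/k}}\psi(t_k)}_{L^2}\ge t_k^{-1/k},\qquad k=1,2,\dots.
\end{equation}
If $n=2$, every solution with data in $X_0$ is global.
\end{theorem}

From \eqref{Growth} we get, for all $s>0$ and $0\le\theta<1$,
\[
  \norm{\psi(t_k)}_{H^s}\ge t_k^{s-o(1)},
  \qquad
  \norm{\psi(t_k)}_{G^{t_k^{-\theta},0}}\ge\exp\bigl(t_k^{1-\theta-o(1)}\bigr).
\]
In particular, an argument which controls the Gevrey norm by a power of $1/\sigma(t)$ cannot give $\sigma(t)= t^{-\theta}$ for \eqref{DKG} with $0<\theta<1$, however small the data. Data independent of $x_3$ show that small global solutions satisfying \eqref{Growth} exist also for $n=3$.

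Our second result is set in the plane. Let
\[
  \alpha^1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
  \alpha^2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
  \beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and consider two $\C^2$-valued spinors coupled to one meson field,
\begin{equation}\label{Two}
\left\{
\begin{aligned}
  i\partial_t\psi_j &= (\alpha\cdot D+M_j\beta-\phi\Gamma_j)\psi_j,\qquad j=1,2,
  \\
  (\partial_t^2-\Delta+m^2)\phi &= \sum\nolimits_j\innerprod{\Gamma_j\psi_j}{\psi_j}.
\end{aligned}
\right.
\end{equation}

\begin{theorem}\label{Thm2}
Consider \eqref{Two} on $\R^2$ with $\Gamma_j=g_j\beta$, where $0<M_1<M_2$, $g_1M_1=g_2M_2>0$ and $m>0$. Let $\sigma_0>0$. There exist a standing wave with data $U^0\in X_0$ and constants $c,p>0$ such that the following holds. For each large $T$ there is a global solution satisfying
\begin{equation}\label{FiniteGrowth}
  \norm{P_{\ge ct/(\log T)^{p}}\,\psi_1(t)}_{L^2}\ge c\qquad\text{for } 0\le t\le T,
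\end{equation}
and the data of these solutions converge to $U^0$ in $X_0$ as $T\to\infty$.
\end{theorem}

The two masses, and hence the two couplings, may be arbitrarily close to each other.

These theorems do not settle the problem of \cite{Selberg} in its original form. They do not cover a single two-component spinor on $\R^2$. They show that the Gevrey norms become large, not that they become infinite, so they give no upper bound on the radius of analyticity itself. Nor do we prove a matching upper bound on the growth.

The mechanism is the following. The negative-frequency part of a spinor carries negative energy, so a bound state containing both signs can have total mass zero. Such a state can accelerate without an external force. This is the runaway motion described by Bondi \cite{Bondi}. It has been observed in optics \cite{Wimmer} and studied numerically for coupled Schr\"odinger equations and in general relativity \cite{SM,SN}. If the proper acceleration is a constant $a$, the Lorentz factor at time $t$ is $\sqrt{1+a^2t^2}$, and the Lorentz contraction raises the frequency by this factor. The proof has three parts.
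\begin{itemize}
\item[(i)] We construct a state which is stationary in a uniformly accelerated frame, up to an error $e^{-c/a}$. It bifurcates from the Schr\"odinger ground state, like the solitary waves in \cite{CGG,CS}. The obstruction to accelerating it turns out to be exactly its total energy, which we tune to zero.
\item[(ii)] This state may be linearly unstable, and we know nothing about its spectrum. We show that a band-limited correction of the data nevertheless reduces the growth of perturbations to $e^{\eps\tau}$ in the proper time $\tau$, provided $a$ is below a power of $\eps$. The correction is found by duality, as in control theory \cite{Lions}. Since $\tau\le a^{-1}\log T$, the choice $\eps\sim1/\log T$ suffices.
\item[(iii)] On the cylinder, two transverse Fourier modes act as two spinors on the line, and they satisfy the relation $g_1M_1=g_2M_2$ automatically. The resulting waves are arbitrarily small, so they can be added far away to any solution. Baire's theorem, used as in \cite{Hani,GG}, then gives Theorem \ref{Thm1}.
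\end{itemize}

Section \ref{Reform} contains the reduction to \eqref{Two} and the accelerated coordinates. In Section \ref{MainProof} we state two intermediate theorems and deduce the main results from them. Section \ref{Spaces} collects the function spaces. Part (i) is carried out in Section \ref{Profile} and part (ii) in Sections \ref{Linear} and \ref{Exact}. Section \ref{Global} gives a short proof of global existence in two dimensions.

\section{Reformulation of the system}\label{Reform}

We will treat \eqref{Two} on $\R^d$, $d\in\{1,2\}$, under the assumption
\begin{equation}\label{Hyp}
\begin{gathered}
  \Gamma_j=g_j\beta+g_j'\alpha^2,\qquad g_j,g_j'\in\R,\qquad g_j'=0\text{ if }d=2,
  \\
  m>0,\qquad 0<M_1<M_2,\qquad g:=g_1M_1=g_2M_2>0 .
\end{gathered}
\end{equation}
Note that $\Gamma_j$ anticommutes with $\alpha^1,\dots,\alpha^d$.

The case $d=1$ is contained in \eqref{DKG}. All choices of the Dirac matrices are unitarily equivalent, so we may take
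\[
  \balpha^1=\begin{pmatrix}\alpha^1&0\\0&\alpha^1\end{pmatrix},\quad
  \balpha^2=\begin{pmatrix}-\alpha^2&0\\0&\alpha^2\end{pmatrix},\quad
  \balpha^3=\begin{pmatrix}0&\alpha^2\\\alpha^2&0\end{pmatrix},\quad
  \bbeta=\begin{pmatrix}\beta&0\\0&\beta\end{pmatrix}.
\]
Put $M_1=M$ and $M_2=\sqrt{M^2+1}$. A rotation about the first axis gives a unitary matrix $V$, commuting with $\alpha^1$, such that $V^*(\alpha^2+M\beta)V=M_2\beta$ and $V^*\beta V=(M\beta-\alpha^2)/M_2$. Then
\begin{equation}\label{Ansatz}
  \psi=\bigl(\psi_1(t,x_1),\,e^{ix_2}V\psi_2(t,x_1)\bigr),\qquad \phi=\phi(t,x_1)
\end{equation}
solves \eqref{DKG} if and only if \eqref{Two} holds with $\Gamma_1=\beta$ and $\Gamma_2=V^*\beta V$. Here $g_1=1$ and $g_2=M/M_2$, so \eqref{Hyp} is satisfied.

We write both systems in first-order form, for $U=(\psi,\phi,\partial_t\phi)$, as
\[
  \partial_tU=\mathcal AU+\mathcal N(U,U),
\]
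where $\mathcal A$ is the free generator and $\mathcal N$ is symmetric and bilinear over $\R$. Let $\HH^k=H^k\times H^{k+1}\times H^k$. Since $\mathcal N$ is bounded on $\HH^2$, the problem is locally well posed in $\HH^2$, and solutions depend continuously on the data and on error terms. Higher regularity persists, and the speed of propagation is at most $1$. Each $\norm{\psi_j(t)}_{L^2}$ is conserved for \eqref{Two}.

For $a>0$ we use coordinates $(\tau,y)$ on the wedge $x_1+a^{-1}>\abs{t}$, defined by
\[
  t=(a^{-1}+y_1)\sinh a\tau,\qquad a^{-1}+x_1=(a^{-1}+y_1)\cosh a\tau,\qquad x_2=y_2 .
\]
With $N=1+ay_1$ we have $dt\,dx=N\,d\tau\,dy$ and
\[
  \partial_t+\alpha^1\partial_{x_1}=e^{-a\tau\alpha^1}\bigl(N^{-1}\partial_\tau+\alpha^1\partial_{y_1}\bigr).
\]
Hence the substitution
\begin{equation}\label{Subst}
  \psi_j=e^{a\tau\alpha^1/2}\,e^{-i\omega_j\tau}N^{-1/2}\Psi_j,\qquad \phi=\Phi,
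\end{equation}
with $\omega_j\in\R$, transforms \eqref{Two} into
\begin{equation}\label{Rindler}
\left\{
\begin{aligned}
  &N^{-1}(i\partial_\tau+\omega_j)\Psi_j=(\alpha\cdot D+M_j\beta-\Phi\Gamma_j)\Psi_j,
  \\
  &N^{-1}\partial_\tau^2\Phi-\nabla\cdot(N\nabla\Phi)+Nm^2\Phi=S(\Psi):=\sum\nolimits_j\innerprod{\Gamma_j\Psi_j}{\Psi_j}.
\end{aligned}
\right.
\end{equation}

\section{Proof of the main theorems}\label{MainProof}

The first ingredient, proved in Section \ref{Global}, extends the smooth case of \cite{GP}.

\begin{theorem}\label{GWP}
For \eqref{DKG} with $n=2$, and for \eqref{Two} on $\R^2$ with $\Gamma_j=g_j\beta$, every solution with data in $\bigcap_k\HH^k$ is global.
\end{theorem}

The second is the core of the paper. Its proof is completed in Section \ref{Exact}.

\begin{theorem}\label{Accel}
Assume \eqref{Hyp} and let $\sigma_0>0$. For each sufficiently small $\eta>0$, the system \eqref{Two} on $\R^d$ has a standing wave whose data satisfy $\norm{U^0}_{X_0}\le C_0\eta^{1-d/2}$, with $C_0$ independent of $\eta$, and there are $c,p>0$ with the following property. For each large $T$ there is a solution on $[0,T]$ satisfying \eqref{FiniteGrowth}, and its data converge to $U^0$ in $X_0$ as $T\to\infty$.
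\end{theorem}

Theorem \ref{Thm2} follows at once from these two results.

\subsection{Proof of Theorem \ref{Thm1}}

Let $O_k\subset X_0$ be the set of data for which the solution exists up to some time $t>k$ with
\[
  \norm{P_{\ge t^{1-1/k}}\psi(t)}_{L^2}>t^{-1/k}.
\]
This set is open. We claim that its closure contains the data of every solution $U$ which exists for all $t\ge0$.

Given $\delta>0$, apply Theorem \ref{Accel} with $d=1$, first taking $\eta$ small and then $T$ large. By \eqref{Ansatz} we obtain a solution $U'$ of \eqref{DKG} on $[0,T]$, with $T>k$, such that $\norm{U'(0)}_{X_0}<\delta$ and
\[
  \norm{P_{\ge T^{1-1/k}}\psi'(T)}_{L^2}>T^{-1/k}.
\]
Let $U'_L$ be its translate by $L$ in $x_1$. The sum $U+U'_L$ solves the system up to the error $2\mathcal N(U,U'_L)$. This tends to zero in $C([0,T];\HH^2)$ as $L\to\infty$, because $U(t)$ and $U'(t)$ range over compact subsets of $\HH^2$. So for large $L$ the solution with data $U(0)+U_L'(0)$ exists on $[0,T]$, and its distance from $U+U'_L$ tends to zero. Since $U'_L(T)\rightharpoonup0$,
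\[
  \liminf_{L\to\infty}\norm{P_{\ge T^{1-1/k}}(\psi+\psi'_L)(T)}_{L^2}\ge\norm{P_{\ge T^{1-1/k}}\psi'(T)}_{L^2}.
\]
Thus $U(0)+U_L'(0)\in O_k$ for large $L$, which proves the claim.

The boundary of an open set is closed and nowhere dense, so $\mathcal R=X_0\setminus\bigcup_k\partial O_k$ is a dense $G_\delta$. By the claim, data in $\mathcal R$ with a global solution belong to every $O_k$, and this gives \eqref{Growth}. The last assertion is Theorem \ref{GWP}. \qed

\section{Function spaces}\label{Spaces}

Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$ on $\R^d$. It is smooth, and all its derivatives are $O(e^{-\abs{y}})$. The operators $L_-=-\Delta+1-Q^2$ and $L_+=-\Delta+1-3Q^2$ satisfy
\begin{equation}\label{Kernels}
  \ker L_-=\operatorname{span}\{Q\},\qquad \ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\};
\end{equation}
see \cite{Weinstein,Kwong}. Moreover $Q\in G^{2\sigma_1,2}$ for some $\sigma_1>0$. Indeed, the symbol $w=\exp(\sigma\min(\norm{\xi},R))$ is submultiplicative and $w\le1+\sigma\norm{\xi}w$. From $Q=(1-\Delta)^{-1}Q^3$ we get
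\[
  \norm{w(D)Q}_{H^2}\le\norm{Q}_{H^2}+C\sigma\norm{w(D)Q}_{H^2}^3,
\]
and continuity in $\sigma$ gives a bound uniform in $R$ for small $\sigma$.

For $k=1,2$, let $Y^k$ be the Banach space with norm
\[
  \norm{f}_{Y^k}=\max_{z\in\{\pm\sigma_1\}^d}\norm{f(\cdot+iz)}_{H^k}+\max_{\nu\in\{\pm1/4\}^d}\norm{e^{\nu\cdot y}f}_{H^k},
\]
where $f(\cdot+iz)=e^{-z\cdot D}f$. The first term is equivalent to the $G^{\sigma_1,k}$ norm. Let $\mathcal O$ be the space of bounded holomorphic functions of $y_1$ on $\abs{\im y_1}<2\sigma_1$ which are real on $\R$.

\begin{lemma}\label{YLemma}
The following statements hold, and they remain true with $H^k$ in place of $Y^k$.
\begin{enumerate}
\item Complex conjugation and multiplication by elements of $Y^2$ or $\mathcal O$ are bounded on $Y^k$. Multiplication by $Q^2$ is compact from $Y^2$ to $Y^1$.
\item For $\kappa$ near $1$, the operators $(D^2+\kappa)^{-1}$ and $D(D^2+\kappa)^{-1}$ are bounded from $Y^1$ to $Y^2$.
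\item Let $\ell\in\mathcal O$ with norm at most $1$, let $N=1+\eta^2\ell$, and let $\eta$ be small. Then $\mathcal K=(Nm^2-\eta^2\nabla\cdot N\nabla)^{-1}$ is uniformly bounded on $Y^2$, and $\mathcal K-m^{-2}=O(\eta)$ as an operator from $Y^2$ to $Y^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by applying the corresponding facts for $H^k(\R^d)$, $d\le2$, to each term of the norm. Fourier multipliers commute with $e^{-z\cdot D}$, and conjugation by $e^{\nu\cdot y}$ replaces $D$ by $D+i\nu$. This gives (2). It also gives (3) for $\mathcal K_0=(m^2-\eta^2\Delta)^{-1}$, and shows that $\mathcal K_0(\ell m^2-\eta^2\nabla\cdot\ell\nabla)$ is uniformly bounded on $Y^2$. A Neumann series then gives $\mathcal K=\mathcal K_0+O(\eta^2)$ on $Y^2$.
\end{proof}

\section{The accelerated profile}\label{Profile}

We look for $\tau$-independent solutions of \eqref{Rindler}, with $N$ modified far from the origin.

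\begin{proposition}\label{ProfileProp}
Assume \eqref{Hyp} and let $\sigma_0>0$. For each sufficiently small $\eta>0$ there are $a_0>0$ and $c_0\in(0,1/2)$ such that the following holds for $0\le a\le a_0$. There are a smooth function $N_a(y_1)\in[1/2,2]$ with bounded derivatives, $N_0=1$, and a $\tau$-independent solution $(\Psi^a,\Phi^a)$ of \eqref{Rindler} with $N=N_a$ and frequencies $\omega_j^a$, such that:
\begin{enumerate}
\item[(a)] $\abs{\partial^k(N_a-1-ay_1)}\le C_ke^{-c_0/a}$ for $\abs{y_1}\le c_0/a$ and all $k$;
\item[(b)] $\abs{\partial^\mu\Psi^a}+\abs{\partial^\mu\Phi^a}\le C_\mu e^{-c_0\abs{y}}$ for all $\mu$;
\item[(c)] $\norm{\Psi^a-\Psi^0}_{L^\infty}+\norm{\Phi^a-\Phi^0}_{L^\infty}+\abs{\omega^a-\omega^0}\le Ca$;
\item[(d)] $U^a:=(N_a^{-1/2}\Psi^a,\Phi^a,0)\to U^0$ in $X_0$ as $a\to0$, and $\norm{U^0}_{X_0}\le C_0\eta^{1-d/2}$ with $C_0$ independent of $\eta$;
\item[(e)] the first component of $\Psi_1^0(0)$ is larger in modulus than the second.
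\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Rescaling.} We seek the solution in the form $\eta\Psi(\eta y)$, $\eta^2\Phi(\eta y)$, with $N_a(y_1)=N(\eta y_1)$ and $a=\eta^3b$. For a small $\delta>0$ put
\[
  I=\mathbf 1_{[-\delta/b,\delta/b]}*\pi^{-1/2}e^{-y_1^2},\qquad
  \ell=b\int_0^{y_1}I,\qquad N=1+\eta^2\ell,
\]
with $I=1$ and $\ell=0$ when $b=0$. Then $0\le I\le1$ on $\R$ and $\norm{\ell}_{\mathcal O}\le\delta+Cb$. On $\abs{y_1}\le\delta/(2b)$, the function $\ell-by_1$ and its derivatives are $O(e^{-c/b^2})$, which gives (a). The equations become $\Phi=\mathcal KS(\Psi)$ and
\begin{equation}\label{Scaled}
  (\eta\alpha\cdot D+M_j\beta-\eta^2\Phi\Gamma_j-\omega_j/N)\Psi_j=0 .
\end{equation}
We take $\omega_j=\iota_j(M_j^2-\eta^2\kappa_j)^{1/2}$, where $\iota_1=1$, $\iota_2=-1$, $\kappa_1=1$, and $\kappa_2$ is an unknown. We work in the real subspace of $Y^2$ defined by
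\[
  \Psi_j(y_1,y_2)=\iota_j\beta\,\overline{\Psi_j(y_1,-y_2)},
\]
with $y_2$ omitted if $d=1$. All the operators below preserve this symmetry.

Let $e_1,e_2$ be the standard basis of $\C^2$, and set $Z_1=(\partial_1Q)e_1$, $Z_2=0$. With $\Phi=\mathcal KS(\Psi)$ define
\begin{align*}
  F_j&=\Psi_j-(D^2+\kappa_j)^{-1}(\eta\alpha\cdot D+M_j\beta+\omega_j)\bigl[(\Phi\Gamma_j-\omega_j\ell/N)\Psi_j+\lambda Z_j\bigr],
  \\
  E&=\int I\Bigl(\sum\nolimits_j\omega_jN^{-2}\abs{\Psi_j}^2+\tfrac12\eta^2\bigl(\eta^2\abs{\nabla\Phi}^2+m^2\Phi^2\bigr)\Bigr)dy .
\end{align*}
We will solve
\[
  \mathcal F(\Psi,\kappa_2,\lambda):=\Bigl(F_1,F_2,E,\re\int\innerprod{\Psi_1}{Z_1}\,dy\Bigr)=0 .
\]
Since $(\eta\alpha\cdot D+M_j\beta)^2-\omega_j^2=\eta^2(D^2+\kappa_j)$, the equation $F_j=0$ implies \eqref{Scaled} with right-hand side $\eta^2\lambda Z_j$. For $b=0$, $E$ is the rescaled total energy.

\emph{Step 2: The limit problem.} Let $\eta$, $\delta$ and $b/\delta$ tend to zero. By Lemma \ref{YLemma}, $\mathcal F$ converges in $C^1$, on bounded subsets of $Y^2\times\R^2$ with $\kappa_2$ near $1$, to the map $\mathcal F_*$ obtained by setting $\eta=0$, $\ell=0$, $I=1$. The equation $\mathcal F_*=0$ says that $\Psi_j=u_je_j$, where $\re\int u_1\partial_1Q=0$ and
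\begin{gather*}
  (-\Delta+\kappa_j)u_j=\frac{2g}{m^2}\bigl(g_1\abs{u_1}^2-g_2\abs{u_2}^2\bigr)u_j+2M_1\lambda\,\delta_{j1}\partial_1Q,
  \\
  M_1\norm{u_1}_{L^2}^2=M_2\norm{u_2}_{L^2}^2 .
\end{gather*}
Let $A_j=AM_j^{-1/2}$ and $k_j=2gg_jA_j^2/m^2=2g^2A^2/(mM_j)^2$. Since $M_1<M_2$, we can choose $A>0$ so that $k_1-k_2=1$. Then $u_j=A_jQ$, $\kappa_2=1$, $\lambda=0$ is a solution.

At this point, $D\mathcal F_*$ is a compact perturbation of the identity, both on $Y^2\times\R^2$ and on $H^2\times\R^2$. We show that it is injective. An element of the kernel has spinor components $A_j(r_j+is_j)e_j$, with $r_j$ even and $s_j$ odd in $y_2$, and $s_j=0$ if $d=1$. With $r=k_1r_1-k_2r_2$, and with $\kappa'$, $\lambda'$ nonzero multiples of the variations of $\kappa_2$, $\lambda$, it satisfies
\begin{gather*}
  L_-s_j=0,\qquad L_-r_1=2Q^2r+\lambda'\partial_1Q,\qquad L_-r_2=2Q^2r+\kappa'Q,
  \\
  \int Q(r_1-r_2)=0,\qquad\int r_1\partial_1Q=0 .
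\end{gather*}
By \eqref{Kernels}, $s_j=0$. Pairing the equation for $r_1-r_2$ with $Q$ gives $\kappa'=0$. Then $L_+r=k_1\lambda'\partial_1Q$, and pairing with $\partial_1Q$ gives $\lambda'=0$. Hence $r$ is a multiple of $\partial_1Q$ and $r_1-r_2$ is a multiple of $Q$. The two constraints now give $r_1=r_2=r=0$.

So $D\mathcal F_*$ is an isomorphism of both spaces. By the contraction principle, if we fix $\delta$ small and take $\eta$ and $b$ small, $\mathcal F$ has a zero $z_b$ as close as we like in $Y^2\times\R^2$ to the above solution.

\emph{Step 3: The multiplier vanishes.} Pair the equation for $\Psi_j$ with $2\partial_1\Psi_j$, take the real part and sum over $j$. After integration by parts,
\[
  2\eta^2\lambda\re\int\innerprod{Z_1}{\partial_1\Psi_1}
  =\eta^2\int S(\Psi)\,\partial_1\Phi-\int N'N^{-2}\sum\nolimits_j\omega_j\abs{\Psi_j}^2 .
\]
The equation for $\Phi$ gives $\int S(\Psi)\partial_1\Phi=-\frac12\int N'(\eta^2\abs{\nabla\Phi}^2+m^2\Phi^2)$. Since $N'=\eta^2bI$, the right-hand side above equals $-\eta^2bE$, which is zero. The integral on the left is close to $A_1\norm{\partial_1Q}_{L^2}^2\neq0$. Hence $\lambda=0$.

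\emph{Step 4: Bounds.} The uniform bound in $Y^2$ controls all Sobolev norms and an exponentially weighted $L^2$ norm, so (b) follows by interpolation on unit balls. Part (e) holds because $\Psi_1$ is uniformly close to $A_1Qe_1$.

Fix $\eta$, and write $\mathcal F_b$ to indicate the dependence on $b$. The zero $z_0$ decays exponentially, and $\ell$ and its derivatives are $O(b\angles{y_1})$. Hence $\mathcal F_b(z_0)=O(b)$ in $H^2\times\R^2$. On the segment from $z_0$ to $z_b$, the operator $D\mathcal F_b$ is close to the isomorphism $D\mathcal F_*$ also in the operator norm of $H^2\times\R^2$. Therefore $z_b-z_0=O(b)$ in this space. The same bound then holds for the difference of the functions $\Phi$, and (c) follows.

Finally, after undoing the scaling, the first two components of $U^a$ are bounded in $G^{\sigma_1/\eta,2}$ and converge in $H^2$. If $\sigma_1/\eta>\sigma_0$, they converge in $X_0$ by interpolation. The bound on $U^0$ follows from the scaling.
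\end{proof}

From now on $\eta$ is fixed, $N=1+ay_1$, and constants are independent of $a$ and of the parameters $\eps$, $T$ introduced below. Fix $\Theta\in C_c^\infty(\abs{y}<1)$ with $\Theta=1$ for $\abs{y}\le1/2$, and let $\Theta_a=\Theta(ay/c_0)$. Inserting $\Theta_a\Psi^a$, $\Theta_a\Phi^a$ and $\omega^a$ in \eqref{Subst} defines a smooth function $\tilde U=(\tilde\psi,\tilde\phi,\partial_t\tilde\phi)$ for $t\ge0$. It is supported in the tube
\[
  \mathcal T=\{\abs{y}<c_0/a\}.
\]
In the tube we have $1/2\le N\le3/2$, $\cosh a\tau\le1+2at$, and
\begin{equation}\label{Times}
  t\le2\tau e^{a\tau},\qquad \tau\le a^{-1}\log T\quad\text{if } 0\le t\le T,\ T\ge2,\ a\le1/8 .
\end{equation}
Each derivative in $(t,x)$ costs a factor $\cosh a\tau$. So (a) and (b) give, for some $c_1>0$,
\begin{gather}
  \label{Coeff}
  \abs{\partial_x^\mu\tilde U}\le C_\mu(1+t)^{\abs{\mu}+1},
  \\
  \label{Residual}
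  \norm{\partial_t\tilde U-\mathcal A\tilde U-\mathcal N(\tilde U,\tilde U)}_{\HH^2}+\norm{U^a-\tilde U(0)}_{\HH^3}\le C(1+t)^Ce^{-c_1/a}.
\end{gather}

\section{Linear estimates}\label{Linear}

Let $\LL u=\partial_tu-\mathcal Au-2\mathcal N(\tilde U,u)$, acting on $u=(\chi,\varphi,\varphi_1)$ with $\chi=(\chi_1,\chi_2)$. The aim of this section is a right inverse of $\LL$ with band-limited initial values.

\begin{proposition}\label{Control}
There are $q_1,p_0,C>0$ such that the following holds for all small $\eps>0$, $0<a\le\eps^{p_0}$ and $T\ge2$. There is a linear operator $\mathcal S$ on $C([0,T];\HH^2)$ such that $\LL\mathcal Sf=f$, the Fourier transform of $(\mathcal Sf)(0)$ is supported in $\abs{\xi}\le\eps^{-q_1}$, and
\[
  \norm{\mathcal S}\le C(T/\eps)^C\,T^{\eps/a}.
\]
\end{proposition}

We first record energy inequalities in the original coordinates. Let $\LL u=f$, let $f_\chi$ be the spinor part of $f$, and put
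\[
  e_k=\norm{\chi}_{H^k},\qquad n_k=\norm{(m\varphi,\nabla\varphi,\varphi_1)}_{H^k}.
\]
The potential $\tilde\phi\Gamma_j$ is Hermitian, so only its commutators with derivatives contribute. By \eqref{Coeff}, for $k\le2$,
\begin{equation}\label{Triangular}
\begin{aligned}
  \abs{e_0'}&\le C(1+t)^C\norm{\mathbf 1_{\mathcal T}\varphi}_{L^2_x}+C\norm{f_\chi}_{L^2},
  \\
  \abs{n_k'}&\le C(1+t)^Ce_k+C\norm{f}_{\HH^k},
  \\
  \abs{e_{k+1}'}&\le C(1+t)^C(e_k+n_k)+C\norm{f_\chi}_{H^{k+1}} .
\end{aligned}
\end{equation}
This system is triangular. Everything is controlled, with polynomial loss, by the $L^2$ norm of $\varphi$ in the tube.

Next we pass to accelerated coordinates, transforming $\chi_j$ into $\Xi_j$ as in \eqref{Subst}. The equation $\LL u=(0,0,h)$ becomes
\begin{equation}\label{LinRindler}
\left\{
\begin{aligned}
  i\partial_\tau\Xi_j&=(NH_j-\omega_j^a)\Xi_j-N\varphi B_j,
  \qquad \partial_\tau\varphi=N\varpi,
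  \\
  \partial_\tau\varpi&=\nabla\cdot(N\nabla\varphi)-Nm^2\varphi+2\sum\nolimits_j\re\innerprod{B_j}{\Xi_j}+Nh,
\end{aligned}
\right.
\end{equation}
where $H_j=\alpha\cdot D+M_j\beta-\Theta_a\Phi^a\Gamma_j$ and $B_j=\Theta_a\Gamma_j\Psi_j^a$. We abbreviate this as $\partial_\tau v=\mathsf A_av+(0,0,Nh)$ for $v=(\Xi,\varphi,\varpi)$. The operator $\mathsf A_0$, with $N=\Theta_0=1$, is the linearization at the standing wave. Write
\[
  \norm{f}_\eps=\norm{e^{\eps\tau}f}_{L^2(\tau\ge0,\,y)}.
\]

\subsection{The standing wave}

The next lemma holds whether or not $\mathsf A_0$ has unstable eigenvalues, since $v$ is required to vanish for large $\tau$.

\begin{lemma}\label{Static}
There is $q>0$ such that for all small $\eps>0$ and all $v\in C_c^\infty([0,\infty)\times\R^d)$,
\[
  \norm{\varphi}_\eps\le C\eps^{-q}\Bigl(\norm{v(0)}_{\HH^0}+\norm{e^{\eps\tau}(\partial_\tau-\mathsf A_0)v}_{L^2_\tau\HH^{-1}}\Bigr).
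\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to a compact equation.} Since $\mathsf A_0$ maps $\HH^0$ to $\HH^{-1}$, we may subtract from $v$ a time cutoff times $v(0)$ and assume $v(0)=0$. Let $F=(\partial_\tau-\mathsf A_0)v$. Take the Laplace transform in $\tau$ of the equations and of their complex conjugates, on the line $\re z=-\eps$. By Plancherel's theorem, it suffices to bound $\hat\varphi(z)$ in $L^2$ by $C\eps^{-q}$ times the $\HH^{-1}$ norm of the transform $\hat F(z)$ of $(F,\bar F)$.

We obtain four Dirac equations. We index them by $l$, writing $(H_l,B_l,\zeta_l)$ for $(H_j,B_j,\omega_j^0+iz)$ and $(\overline{H_j},\overline{B_j},\omega_j^0-iz)$. Each $H_l$ is self-adjoint with domain $H^1$, and $\abs{\im\zeta_l}=\eps$. So $(H_l-\zeta_l)^{-1}$ is $O(\eps^{-1})$ on $L^2$ and on $H^{-1}$. For $R_0=(-\Delta+m^2+z^2)^{-1}$, the operators $zR_0\colon L^2\to L^2$ and $R_0\colon H^{-1}\to L^2$ are also $O(\eps^{-1})$. Eliminating the spinors, we find
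\begin{equation}\label{Scalar}
  \hat\varphi=\varphi^0+R_0\sum\nolimits_lB_l^*(H_l-\zeta_l)^{-1}B_l\hat\varphi,\qquad
  \norm{\varphi^0}_{L^2}\le C\eps^{-2}\norm{\hat F}_{\HH^{-1}}.
\end{equation}
Because $\Gamma_j$ anticommutes with $\alpha^1,\dots,\alpha^d$, we have $H_l^2=-\Delta+M_l^2+V_l$, where $V_l$ is multiplication by a matrix function. Choose $\nu>0$ so small that $\rho=e^{-\nu\angles{y}}$ satisfies $\abs{B_l}+\abs{V_l}\le C\rho^2$. By \eqref{Scalar}, it is enough to prove $\norm{\rho\hat\varphi}_{L^2}\le C\eps^{-q}\norm{\varphi^0}_{L^2}$.

Put $w_l=(H_l^2-\zeta_l^2)^{-1}B_l\hat\varphi$ and $R_l=(-\Delta+M_l^2-\zeta_l^2)^{-1}$. Then
\begin{equation}\label{BS}
  w_l=R_l(B_l\hat\varphi-V_lw_l),\qquad
  \hat\varphi=\varphi^0+R_0\sum\nolimits_lB_l^*(H_l+\zeta_l)w_l .
\end{equation}
For $Y=(\rho\hat\varphi,\rho w_l)\in L^2\times H^1$ this reads $Y=\mathcal B(z)Y+(\rho\varphi^0,0)$. Each entry of $\mathcal B(z)$ is one of the operators $\rho R_l\rho$, $0\le l\le4$, composed with a bounded operator into $L^2$ which is affine in $z$. Thus $\mathcal B(z)$ is compact and holomorphic for $\re z<0$.

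\emph{Step 2: Large $z$.} We use Agmon's estimate \cite[Appendix A]{Agmon}: for $j=0,1$, $k^2\in\C\setminus[0,\infty)$ and $\abs{k}\ge1$,
\[
  \norm{\rho\nabla^j(-\Delta-k^2)^{-1}\rho}_{L^2\to L^2}\le C\abs{k}^{j-1}.
\]
Let $W=\sum_l(\norm{\rho\nabla w_l}_{L^2}+\abs{z}\norm{\rho w_l}_{L^2})$. For $\re z<0$ and $\abs{z}$ large, \eqref{BS} gives
\[
  W\le C\norm{\rho\hat\varphi}_{L^2}+C\abs{z}^{-1}W,\qquad
  \norm{\rho\hat\varphi}_{L^2}\le\norm{\rho\varphi^0}_{L^2}+C\abs{z}^{-1}W .
\]
So $\norm{\rho\hat\varphi}_{L^2}\le2\norm{\rho\varphi^0}_{L^2}$ when $\abs{z}$ exceeds a constant independent of $\eps$. The same inequalities show that $1-\mathcal B(z)$ is injective there. By the analytic Fredholm theorem, it is invertible outside a discrete subset of $\re z<0$.

\emph{Step 3: Bounded $z$.} By compactness, it remains to show that every $z_0\in i\R$ has a neighbourhood in which, for $\re z<0$ and some $q$,
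\begin{equation}\label{Poly}
  \norm{(1-\mathcal B(z))^{-1}}\le C\abs{z-z_0}^{-q}.
\end{equation}
We use a threshold expansion in the spirit of \cite{JK}. Let $s=z_0-z$, so that $\re s>0$.

For $\re\kappa>0$, the kernel of $(-\Delta+\kappa^2)^{-1}$ is $e^{-\kappa\abs{y-y'}}/(2\kappa)$ if $d=1$ and $K_0(\kappa\abs{y-y'})/(2\pi)$ if $d=2$. After multiplication by $\rho$ on both sides, this operator continues analytically across $i\R\setminus\{0\}$ in $\kappa$, as a compact operator from $L^2$ to $H^1$. Each of the functions $\kappa^2=m^2+z^2$ and $\kappa^2=M_l^2-\zeta_l^2$ is either nonzero at $z_0$ or has a simple zero there. Recall that $K_0(r)+I_0(r)\log r$ and $I_0(r)$ are entire functions of $r^2$ of exponential type in $r$. It follows that, for small $s$,
\[
  \mathcal B(z)=\mu(s)\,\mathcal E+\mathcal B_1(s^{1/2},s\log s).
\]
Here $\mu(s)=s^{-1/2}$ if $d=1$ and $\mu(s)=\log s$ if $d=2$, the operator $\mathcal E$ has finite rank, and $\mathcal B_1$ is a compact-valued holomorphic function of two variables near $0$.

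Write $\mathcal B_1=\mathcal E'+\mathcal B_2$, with $\mathcal E'$ constant and of finite rank and $\norm{\mathcal B_2}\le1/2$ near $0$. Then
\[
  1-\mathcal B=(1-\mathcal B_2)\bigl(1-(1-\mathcal B_2)^{-1}(\mu\mathcal E+\mathcal E')\bigr),
\]
and the last factor is the identity on a fixed subspace of finite codimension. Its determinant $\mathfrak d(s)$ is a polynomial in $\mu(s)$ whose coefficients are holomorphic in $(s^{1/2},s\log s)$. By Cramer's rule, $\norm{(1-\mathcal B)^{-1}}\le C\abs{s}^{-C}/\abs{\mathfrak d(s)}$.

Collecting powers, we have $\mathfrak d(s)=\sum_{k\ge k_0}s^{k/2}p_k(\log s)$ with polynomials $p_k$. The sum over $k>k_1$ is $o(\abs{s}^{k_1/2})$ for every $k_1$. By Step 2, not all the $p_k$ vanish. If $p_{k_1}$ is the first nonzero one, then $\abs{\mathfrak d(s)}\ge c\abs{s}^{k_1/2}$ for small $s$. This proves \eqref{Poly}.
\end{proof}

\subsection{An observability estimate}

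Let $\mathcal T_T=\mathcal T\cap\{0<t<T\}$, and let $P=1-P_{\ge\Lambda}$ with $\Lambda=\eps^{-q_1}$.

\begin{lemma}\label{Observe}
There are $q_1,p_0>0$ such that the following holds for small $\eps>0$, $0<a\le\eps^{p_0}$ and $T\ge2$. If $h\in C_c^\infty(\mathcal T_T)$ is real and $u$ solves $\LL u=(0,0,h)$ with $u=0$ for $t\ge T$, then
\[
  \sup_{0\le t\le T}\norm{u(t)}_{\HH^0}\le C\eps^{-q_1}\bigl(\norm{Pu(0)}_{\HH^0}+T^{\eps/a}\norm{h}_{L^2}\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The tube.} By finite speed of propagation, the support of $u$ in $t\ge0$ is a compact subset of the wedge. So the corresponding solution $v$ of \eqref{LinRindler} is smooth and compactly supported in $\tau\ge0$, $N>0$. Apply the energy identities for
\[
  \int N^{-1}\abs{\Xi}^2\,dy\qquad\text{and}\qquad\int N(\varpi^2+\abs{\nabla\varphi}^2+m^2\varphi^2)\,dy,
\]
integrating backwards from $\tau=\infty$. Each integration costs a factor $\eps^{-1}$ in the norm $\norm{\cdot}_\eps$, and the sources are supported where $N\sim1$. Hence
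\begin{equation}\label{Xbound}
  \mathcal X:=\norm{\mathbf 1_{\mathcal T}(\Xi,\varphi,\nabla\varphi,\varpi)}_\eps\le C\eps^{-2}\bigl(\norm{\varphi B}_\eps+\norm{h}_\eps\bigr).
\end{equation}

Let $\Theta_*=\Theta(\sqrt a\,y)$. On its support, $\Theta_a=1$ and $\abs{N-1}\le\sqrt a$. By Proposition \ref{ProfileProp}(c), both $\Theta_*(\mathsf A_a-\mathsf A_0)$ and $[\mathsf A_0,\Theta_*]$ are $O(\sqrt a)$ from $\HH^0$ to $\HH^{-1}$, and they only involve the values of $v$ in the tube. Lemma \ref{Static}, applied to $\Theta_*v$, gives
\[
  \norm{\Theta_*\varphi}_\eps\le C\eps^{-q}\bigl(\norm{u(0)}_{\HH^0}+\norm{h}_\eps+\sqrt a\,\mathcal X\bigr).
\]
By Proposition \ref{ProfileProp}(b), $\norm{\varphi B}_\eps\le C\norm{\Theta_*\varphi}_\eps+C\sqrt a\,\mathcal X$. We insert these bounds in \eqref{Xbound}. If $p_0\ge2q+6$, the terms containing $\mathcal X$ can be absorbed, and
\begin{equation}\label{Xfinal}
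  \mathcal X\le C\eps^{-q-2}\bigl(\norm{u(0)}_{\HH^0}+\norm{h}_\eps\bigr).
\end{equation}

\emph{Step 2: High frequencies.} For a large fixed $r$, let
\[
  \mathcal Z=\norm{(1+t)^r\mathbf 1_{\mathcal T}\varphi}_{L^2(t\ge0,\,x)}+\norm{(1+t)^rh}_{L^2_{t,x}} .
\]
By \eqref{Times} and $a\ll\eps$, we have $(1+t)^r\le C\eps^{-r}e^{\eps\tau}$ in the tube. So \eqref{Xfinal} yields
\begin{equation}\label{Zbound}
  \mathcal Z\le C\eps^{-q-2-r}\bigl(\norm{u(0)}_{\HH^0}+\norm{h}_\eps\bigr).
\end{equation}
Integrating \eqref{Triangular} backwards from $t=T$, we find successively that $e_0$, $n_0$ and $e_1$ are at most $C(1+t)^{C-r}\mathcal Z$, with $C$ in the exponent independent of $r$. In particular,
\begin{equation}\label{Sup}
  \sup_{0\le t\le T}\norm{u(t)}_{\HH^0}\le C\mathcal Z .
\end{equation}
Let $\varphi^h$ solve $(\partial_t^2-\Delta+m^2)\varphi^h=h$ and vanish for $t\ge T$. Its data at $t=0$ are bounded in $H^1\times L^2$ by $C\eps^{-1}\norm{h}_\eps$. The equation for $\varphi-\varphi^h$ has a source linear in $\chi$. So the bound on $e_1$ shows that its data are bounded in $H^2\times H^1$ by $C\mathcal Z$. Therefore
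\[
  \norm{P_{\ge\Lambda}u(0)}_{\HH^0}\le C\Lambda^{-1}\mathcal Z+C\eps^{-1}\norm{h}_\eps .
\]
Take $q_1=q+3+r$. Then \eqref{Zbound} allows us to absorb $\norm{u(0)}_{\HH^0}$, and we get
\[
  \norm{u(0)}_{\HH^0}\le C\norm{Pu(0)}_{\HH^0}+C\eps^{-1}\norm{h}_\eps .
\]
Finally, $\norm{h}_\eps\le CT^{\eps/a}\norm{h}_{L^2}$ by \eqref{Times}. The lemma now follows from \eqref{Zbound} and \eqref{Sup}.
\end{proof}

\subsection{Proof of Proposition \ref{Control}}

For $u=(\chi,\varphi,\varphi_1)$ and $u'=(\chi',\varphi',\varphi_1')$ set
\[
  \Omega(u,u')=\int\Bigl(\varphi_1\varphi'-\varphi\varphi_1'+2\sum\nolimits_j\im\innerprod{\chi_j}{\chi_j'}\Bigr)dx .
\]
A direct calculation gives $\frac{d}{dt}\Omega(u,u')=\Omega(\LL u,u')+\Omega(u,\LL u')$. Let $u^h$ denote the solution in Lemma \ref{Observe}. If $\LL u=f$, we obtain
\begin{equation}\label{Duality}
  \iint\varphi h\,dx\,dt=\int_0^T\Omega(f,u^h)\,dt+\Omega\bigl(u(0),u^h(0)\bigr).
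\end{equation}
Put $K=C\eps^{-q_1}T^{1+\eps/a}\sup_t\norm{f(t)}_{\HH^0}$. By Lemma \ref{Observe}, the map
\[
  \bigl(h,Pu^h(0)\bigr)\mapsto\int_0^T\Omega(f,u^h)\,dt
\]
is a linear functional of norm at most $K$ on a subspace of the real Hilbert space $L^2(\mathcal T_T)\times P\HH^0$. We represent it by an element of the closure of that subspace. On $P\HH^0$ the form $\Omega$ is nondegenerate, and all Sobolev norms are equivalent up to powers of $\Lambda$. We thus find $\varphi_*\in L^2(\mathcal T_T)$ and $u_*\in P\HH^0$, depending linearly on $f$, such that
\[
  \int_0^T\Omega(f,u^h)\,dt=\iint\varphi_*h\,dx\,dt-\Omega\bigl(u_*,u^h(0)\bigr)\quad\text{for all } h,
\]
and $\norm{\varphi_*}_{L^2}+\norm{u_*}_{\HH^2}\le C\Lambda^CK$.

Let $\mathcal Sf=u$ be the solution of $\LL u=f$ with $u(0)=u_*$. By \eqref{Duality}, $\varphi=\varphi_*$ in $\mathcal T_T$. Integrating \eqref{Triangular} forwards, we bound $e_0,n_0,e_1,n_1,e_2,n_2$ in turn and obtain the stated estimate. \qed

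\section{Self-accelerating solutions}\label{Exact}

We now prove Theorem \ref{Accel}. The standing wave is the case $a=0$ of Proposition \ref{ProfileProp}. Fix $p>\max(p_0,q_1,1)$. For large $T$ set
\[
  \eps=\frac{c_1}{8\log T},\qquad a=\eps^p .
\]
Then $T^{\eps/a}=e^{c_1/(8a)}$, and every fixed power of $T/\eps$ is $e^{o(1/a)}$. So $\norm{\mathcal S}\le e^{c_1/(4a)}$.

Let $r=U^a-\tilde U(0)$, regarded as a function independent of $t$. The function $U=\tilde U+r+u$ solves \eqref{Two} provided
\begin{equation}\label{Fixed}
  u=\mathcal S\bigl(f_0+\mathcal N(r+u,r+u)\bigr),
  \qquad f_0=-\partial_t\tilde U+\mathcal A\tilde U+\mathcal N(\tilde U,\tilde U)-\LL r .
\end{equation}
By \eqref{Coeff} and \eqref{Residual}, $f_0$ and $r$ have norm at most $e^{-7c_1/(8a)}$ in $C([0,T];\HH^2)$. Hence the right-hand side of \eqref{Fixed} is a contraction of the ball of radius $e^{-c_1/(2a)}$ in this space. Let $u$ be its fixed point.

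The data of $U$ are $U^a+u(0)$, and $u(0)$ has frequencies at most $\eps^{-q_1}$. Since $p>q_1$,
\[
  \norm{u(0)}_{X_0}\le C\exp\Bigl(2\sigma_0\eps^{-q_1}-\frac{c_1}{2}\eps^{-p}\Bigr)\longrightarrow0 .
\]
By Proposition \ref{ProfileProp}(d), the data converge to $U^0$ in $X_0$.

It remains to prove \eqref{FiniteGrowth}. By parts (b), (c) and (e) of Proposition \ref{ProfileProp}, there are $r_0,c>0$ such that the components $\Psi^{(1)},\Psi^{(2)}$ of $\Psi_1^a$ satisfy $\abs{\Psi^{(1)}}-\abs{\Psi^{(2)}}\ge c$ for $\abs{y}\le r_0$ and small $a$. There,
\[
  \abs{\tilde\psi_1}^2=N^{-1}\innerprod{e^{a\tau\alpha^1}\Psi_1^a}{\Psi_1^a}\ge N^{-1}\cosh(a\tau)\bigl(\abs{\Psi^{(1)}}-\abs{\Psi^{(2)}}\bigr)^2 .
\]
At a fixed time $t\in[0,T]$ we have $dx_1=dy_1/\cosh a\tau$, and $\cosh a\tau$ is comparable to $\gamma=\sqrt{1+a^2t^2}$. Thus the set $\abs{y}\le r_0$ lies in a strip $\Sigma$ of width $C/\gamma$ in $x_1$, and $\norm{\tilde\psi_1(t)}_{L^2(\Sigma)}\ge c$. The same holds for $\psi_1$, because $r+u$ is exponentially small. On the other hand, Bernstein's inequality in $x_1$ and conservation of charge give
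\[
  \norm{(1-P_{\ge\Lambda})\psi_1(t)}_{L^2(\Sigma)}\le C(\Lambda/\gamma)^{1/2}\qquad\text{for all }\Lambda>0 .
\]
Taking $\Lambda$ to be a small multiple of $\gamma$, we get $\norm{P_{\ge c\gamma}\psi_1(t)}_{L^2}\ge c$. Since $\gamma\ge at\ge ct/(\log T)^p$, the proof is complete. \qed

\section{Global existence in two dimensions}\label{Global}

We prove Theorem \ref{GWP} by a logarithmic estimate of Brezis-Gallouet type \cite{BG}. We write the proof for \eqref{DKG}; it is the same for \eqref{Two}. Suppose the solution exists on $[0,T^*)$ with $T^*<\infty$, and allow constants to depend on $T^*$ and the data. On the cylinder, the argument involving light cones is applied to the periodic extension to $\R^2$. Put
\begin{gather*}
  \mathcal M(t)=2+\sup_{t'\le t}\norm{\psi(t')}_{H^4},
  \\
  A_k(t)=1+\sum_{\abs{\mu}\le k}\Bigl(\norm{\partial^\mu\psi(0)}_{L^2}+\int_0^t\norm{[\partial^\mu,\phi]\psi}_{L^2}\,dt'\Bigr),
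\end{gather*}
where $\partial^\mu$ denotes spatial derivatives. Then $A_0$ is constant and $\norm{\psi(t)}_{H^k}\le CA_k(t)$.

Fix $(t,x)$, and foliate the part of its solid backward light cone in $t'\ge0$ by the hyperboloids $\mathbb H_s$ on which $(t-t')^2-\abs{x-x'}^2=s^2$. The volume element is $ds\,dS$, where $dS$ is the induced measure on $\mathbb H_s$. At a point of $\mathbb H_s$ with future unit normal $(\cosh\vartheta,e\sinh\vartheta)$, let $\mathsf b=\exp(-\vartheta\,e\cdot\balpha/2)$. The normal component of the current $(\abs{\chi}^2,\innerprod{\balpha\chi}{\chi})$ of a spinor $\chi$ is $\abs{\mathsf b\chi}^2$. The divergence theorem therefore gives
\[
  \int_{\mathbb H_s}\abs{\mathsf b\,\partial^\mu\psi}^2\,dS\le CA_{\abs{\mu}}(t)^2 .
\]
Since $\mathsf b\bbeta\mathsf b=\bbeta$, we have $\abs{\innerprod{\bbeta\chi}{\chi'}}\le\abs{\mathsf b\chi}\abs{\mathsf b\chi'}$. Hence
\[
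  \int_{\mathbb H_s}\abs{\partial^\mu\innerprod{\bbeta\psi}{\psi}}\,dS\le C\sum_{i+j=\abs{\mu}}A_iA_j .
\]
The retarded fundamental solution of the Klein-Gordon equation is $\cos(ms)/(2\pi s)$. We use the last bound for $s\ge\mathcal M^{-2}$. The integral of $1/s$ over the region $s\le\mathcal M^{-2}$ is $O(\mathcal M^{-2})$, and there we use $\abs{\partial^\mu\innerprod{\bbeta\psi}{\psi}}\le C\mathcal M^2$ for $\abs{\mu}\le2$. The result is
\[
  \norm{\nabla\phi(t)}_{L^\infty}\le CA_1\log\mathcal M,\qquad
  \norm{\nabla^2\phi(t)}_{L^\infty}\le C(A_2+A_1^2)\log\mathcal M .
\]
Consequently $A_1'\le CA_1\log\mathcal M$ and $A_2'\le C(A_2+A_1^2)\log\mathcal M$, so that
\[
  \log A_2(t)\le C+C\int_0^t\log\mathcal M(t')\,dt' .
\]
For $k\ge2$, the space $H^k$ is an algebra, and the energy inequalities give
\[
  \norm{\phi(t)}_{H^{k+1}}\le C+C\sup_{t'\le t}\norm{\psi(t')}_{H^k}^2,\qquad
  \frac{d}{dt}\norm{\psi}_{H^{k+1}}\le C\norm{\phi}_{H^{k+1}}\norm{\psi}_{H^k}.
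\]
Taking $k=2,3$, we get $\mathcal M\le CA_2^9$. Thus $\log\mathcal M(t)\le C+C\int_0^t\log\mathcal M$, and $\mathcal M$ is bounded by Gr\"onwall's inequality. So the solution stays bounded in $\HH^2$ and extends beyond $T^*$. The argument for negative times is the same. \qed

\end{document}
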